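\documentclass[a4paper,12pt,oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools}
\usepackage{hyperref}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks

\title{Balls minimise Riesz capacities of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Among compact subsets of $\mR^d$ of given volume, the ball is known to have the smallest Riesz $p$-capacity if $d-2\le p<d$. In this range the kernel belongs to Brownian motion or to an isotropic stable process, and symmetrisation applies. The range $-2<p<d-2$, which contains logarithmic capacity in space, is the subject of a conjecture going back to questions of P\'olya and Szeg\H{o} and of Mattila.

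We prove this conjecture, in the stronger form in which Newtonian capacity is fixed instead of volume, and we determine the cases of equality. The proof follows two independent points of closest reach across the level sets of a Newtonian potential. It shows that, among probability measures with given bounds on their Newtonian potentials, uniform measures on concentric spheres maximise the mutual energy for every radial superharmonic kernel. We also deduce a pointwise symmetrisation principle in the Sobolev spaces $\dot H^s(\mR^d)$ for all $1<s<d/2$.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{intro}

Finding the set of least capacity among sets of given volume is one of the oldest problems of potential theory. Let $d\ge 2$ and, for $p<d$ and $r>0$, put
\[
k_p(r)=\frac{r^{-p}-1}{p}\quad\text{if }p\neq0,\qquad k_0(r)=-\log r .
\]
These functions are decreasing, and we extend them to $r=0$ by their limits. The Riesz $p$-capacity of a non-empty compact set $K\subset\mR^d$ is the number $\Capa_p(K)\ge 0$ determined by
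\begin{equation}\label{defcap}
k_p\big(\Capa_p(K)\big)=\inf_{\nu}\iint k_p(|x-y|)\,\nu(\dd x)\,\nu(\dd y),
\end{equation}
where $\nu$ runs through the probability measures on $K$. Minimisers are called equilibrium measures. With this normalisation capacity scales like a length. The value $p=0$ gives logarithmic capacity. We call $\Capa_{d-2}$ Newtonian capacity, also when $d=2$. Writing $|\cdot|$ for Lebesgue measure, the question is whether
\begin{equation}\label{iso}
\Capa_p(K)\ge \Capa_p(B)\qquad\text{whenever $B$ is a closed ball with $|B|=|K|$.}
\end{equation}

\smallskip

The best known case is $p=d-2$. There \eqref{iso} is the isocapacitary inequality associated with Poincar\'e, Faber, Carleman, P\'olya and Szeg\H{o}. For $d\geq 3$ it holds because Newtonian capacity is given by a minimal Dirichlet integral, and symmetrisation does not increase Dirichlet integrals.

\smallskip

For $d-2<p<d$ the kernel $|x|^{-p}$ is a multiple of the Green function of the isotropic stable process of index $d-p$, and \eqref{iso} follows from the work of Watanabe \cite{Wat}; see also Betsakos \cite{Bet} and M\'endez-Hern\'andez \cite{Men}. For $p\le-2$ the energy of a ball is minimised by two antipodal atoms (Bj\"orck \cite{Bjo}). Since $\Capa_p(K)\ge 2^{1/p}\diam K$, inequality \eqref{iso} is then a consequence of the isodiametric inequality.

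\smallskip

This leaves $-2<p<d-2$. Here the index $d-p$ exceeds $2$, so there is no stable process, and the Dirichlet integral is replaced by a Sobolev norm of order larger than one, which symmetrisation may increase. Comparisons between volume, Newtonian capacity and logarithmic capacity go back to P\'olya and Szeg\H{o} \cite{PS}, and \eqref{iso} was proposed for Riesz capacities by Mattila \cite{Mat}. Laugesen \cite{Lau} proved minimality results within families of linear images of a symmetric set. Clark and Laugesen \cite{CLratio} placed the problem in a system of conjectures on the sets that maximise $\Capa_q/\Capa_p$. There has been recent progress on the geometry of Riesz capacity for larger exponents, such as the Brunn--Minkowski inequality of \cite{CLBM} for $d-1<p<d$. To the best of our knowledge, however, \eqref{iso} has remained open for $-2<p<d-2$, even for logarithmic capacity in $\mR^3$.

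\smallskip

In this article we prove \eqref{iso} in the whole remaining range. Our construction has a parallel in the work of D\"oring, Kyprianou and Wei{\ss}mann \cite{DKW}. They obtain the harmonic function of a stable process killed on an interval from an avoidance probability, which they compute from the law of the point of closest reach, found by Kyprianou et al.\ \cite{KRS} on the logarithmic scale of the Lamperti--Kiu representation. In our setting the correspondence runs in the opposite direction. For an arbitrary compact set, we let the avoidance probability of Brownian motion define what is meant by closest. The laws of the points of closest reach then form a family of measures which, on the logarithmic scale, joins the equilibrium measure of the set to the uniform measure on a sphere. The new observation is that the energy of \emph{two} independent such points is monotone along the family.

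\smallskip

To state the results, put $g=k_{d-2}$ and write
\[
U^\nu(x)=\int g(|x-y|)\,\nu(\dd y),\qquad x\in\mR^d,
\]
for the Newtonian potential of a compactly supported probability measure $\nu$. Let $B_R$ be the closed ball of radius $R>0$ around the origin and let $\sigma_R$ be the uniform probability measure on $\partial B_R$. By Newton's theorem, $U^{\sigma_R}(x)=g(|x|\vee R)$. We denote by $\cM_R$ the set of compactly supported probability measures $\nu$ such that
\[
U^\nu(x)\le g(R)\qquad\text{for all }x\in\mR^d .
\]
This class contains the Newtonian equilibrium measure of every compact set with $\Capa_{d-2}(K)\ge R$. For a Borel function $k$ on $\mR^d$ that is locally bounded below, set
\[
\cE_k(\nu,\tilde\nu)=\iint k(x-y)\,\nu(\dd x)\,\tilde\nu(\dd y).
\]
We write $\cE_p$ when $k=k_p(|\cdot|)$, and we drop the second argument when $\tilde\nu=\nu$. Our first result is the energy inequality from which everything else follows.

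\begin{theorem}\label{thm_energy}
Let $d\ge2$, $R,\tilde R>0$, $\nu\in\cM_R$ and $\tilde\nu\in\cM_{\tilde R}$. For every radial superharmonic function $k:\mR^d\to(-\infty,\infty]$,
\begin{equation}\label{main}
\cE_k(\nu,\tilde\nu)\le \cE_k(\sigma_R,\sigma_{\tilde R}).
\end{equation}
If $k=k_p(|\cdot|)$ with $-2<p<d-2$, then equality holds if and only if $\nu$ and $\tilde\nu$ are translates of $\sigma_R$ and $\sigma_{\tilde R}$ by one and the same vector.
\end{theorem}

The formal limit $\tilde R=0$, in which $\tilde\nu$ is a point mass, is a one-point moment inequality of the kind studied by Clark and Laugesen \cite{CLmom}. One-point bounds are attained at the centre of the sphere and not on the sphere itself, so integrating them does not give \eqref{main}.

\smallskip

The second result settles \eqref{iso}. It also shows that the ball maximises $\Capa_q/\Capa_p$ for $q=d-2$ and all $-2<p<q$. Call a Borel set \emph{$p$-polar} if it carries no compactly supported probability measure $\lambda$ with $\cE_p(\lambda)<\infty$. Such sets are Lebesgue null, and for $p<0$ they are empty. Put $c_p=\Capa_p(B_1)$.

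\begin{theorem}\label{thm_cap}
Let $d\ge2$ and $-2<p<d-2$. Every non-empty compact set $K\subset\mR^d$ satisfies
\begin{equation}\label{chain}
\Capa_p(K)\ \ge\ c_p\,\Capa_{d-2}(K)\ \ge\ c_p\Big(\frac{|K|}{|B_1|}\Big)^{1/d}.
\end{equation}
If $\Capa_{d-2}(K)>0$, then the first inequality is an equality if and only if there is a closed ball $B$ such that $\partial B\subset K$ and $K\setminus B$ is $p$-polar. If $|K|>0$, then the first and last terms are equal if and only if $K$ is the union of a closed ball and a $p$-polar set.
\end{theorem}

Together with the cases recalled above, this proves \eqref{iso} for every $p<d$. The constants are explicit. For instance, in $\mR^3$ logarithmic capacity, Newtonian capacity and volume are related by
\[
\Capa_0(K)\ \ge\ \frac{2}{\sqrt{\ee}}\,\Capa_1(K)\ \ge\ \frac{2}{\sqrt{\ee}}\Big(\frac{3|K|}{4\pi}\Big)^{1/3}.
\]
We make no claim about the ratios $\Capa_q/\Capa_p$ with $q\ne d-2$.

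\smallskip

Because Theorem \ref{thm_energy} allows two different measures, it can be applied to all level sets of a function at once. This gives a substitute for the symmetrisation inequality whose absence caused the difficulty. For $0<s<d$ let
\[
I_s\phi(x)=\gamma_s\int |x-y|^{s-d}\phi(y)\,\dd y,\qquad 
\gamma_s=\frac{\Gamma((d-s)/2)}{2^s\pi^{d/2}\Gamma(s/2)},
\]
so that $I_s=(-\Delta)^{-s/2}$. For $s<d/2$ the space $\dot H^s=\dot H^s(\mR^d)$ consists of the functions $f=I_s\phi$ with $\phi\in L^2(\mR^d)$, normed by $\|f\|_{\dot H^s}=\|\phi\|_2$. The symmetric decreasing rearrangement of $f$, as a function of the radius, is
\[
f^*(r)=\inf\big\{\lambda\ge0:\ |\{|f|>\lambda\}|\le|B_r|\big\},\qquad r>0 .
\]

\begin{theorem}\label{thm_sym}
Let $1<s<d/2$ and $f\in\dot H^s$. There is a radial, radially non-increasing function $F\in\dot H^s$ such that
\[
F(x)\ge f^*(|x|)\quad\text{for all }x\ne0\qquad\text{and}\qquad \|F\|_{\dot H^s}\le\|f\|_{\dot H^s}.
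\]
Moreover, with $p=d-2s$,
\begin{equation}\label{weak}
\sup_{r>0}\,r^{p/2}f^*(r)\le \gamma_{2s}^{1/2}\,c_p^{-p/2}\,\|f\|_{\dot H^s},
\end{equation}
and the constant in this weak-type Sobolev inequality is optimal.
\end{theorem}

For $s\le1$ the first assertion holds with $F=f^*$ (see Almgren and Lieb \cite{AL}), and for $s=2$ it is a consequence of the comparison theorem of Talenti \cite{Tal}. In general $F$ cannot be replaced by $f^*$, since the rearrangement of a smooth function may have corners.

\section{Preliminaries}\label{sec:pre}

We first list the classical facts used in the proofs and then describe the method. Throughout, $\omega$ is the area of the unit sphere, so that $g'(r)=-r^{1-d}$ and $-\Delta U^\nu=\omega\nu$.

\smallskip

\textbf{Equilibrium measures:} We need three results.
\begin{enumerate}[(i)]
\item If $K$ is compact and $R=\Capa_{d-2}(K)>0$, then $K$ has a unique Newtonian equilibrium measure, and this measure belongs to $\cM_R$. This is Frostman's theorem; see Chapter II of Landkof \cite{Lan} and, for $d=2$, Chapter 3 of Ransford \cite{Ran}.
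\item If $-2<p\le d-2$, then $\sigma_R$ is the $p$-equilibrium measure of $B_R$, and hence also of $\partial B_R$. Thus
\begin{equation}\label{ball}
\cE_p(\sigma_R)=k_p(c_pR),\qquad c_{d-2}=1 .
\end{equation}
See Section 4.6 of Borodachov et al.\ \cite{BHS} and, for $p<0$, Bj\"orck \cite{Bjo}.
\item Every non-empty compact set satisfies $\Capa_{d-2}(K)\ge(|K|/|B_1|)^{1/d}$. See Chapter 11 of Lieb and Loss \cite{LL} for $d\geq 3$ and Chapter 5 of \cite{Ran} for $d=2$.
\end{enumerate}

\smallskip

\textbf{Radial superharmonic kernels:} Fix a smooth radial probability density $\eta$ with $\{\eta>0\}=\{|x|<1\}$ and put $\eta_\delta=\delta^{-d}\eta(\cdot/\delta)$. If $k$ is radial and superharmonic on $\mR^d$, then $k$ is radially non-increasing. The functions $k*\eta_\delta$ are smooth, radial and superharmonic, and they increase to $k$ pointwise as $\delta\downarrow0$; see Chapter 3 of Armitage and Gardiner \cite{AG}.

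Suppose that $\kappa\in C^1(0,\infty)$ and that
\begin{equation}\label{crit}
r\mapsto r^{d-1}\kappa'(r)\quad\text{is non-positive and non-increasing.}
\end{equation}
Then $\kappa$ is a non-decreasing concave function of $g$. Hence $\kappa(|\cdot|)$, extended to the origin by its limit, is superharmonic on $\mR^d$. This applies to $k_p$ for $p\le d-2$, because $r^{d-1}k_p'(r)=-r^{d-2-p}$. Since $k_p$ and $g$ agree to first order at $r=1$, concavity also gives
\begin{equation}\label{kpg}
k_p\le g\qquad\text{for }p\le d-2 .
\end{equation}

\smallskip

\textbf{Points of closest reach:} For $\nu\in\cM_R$ and $t\in\mR$ define
\begin{equation}\label{flow}
\nu_t=-\frac1\omega\,\Delta\big(U^\nu\wedge g(R\ee^t)\big).
\end{equation}
The following picture explains this definition; it is not needed in the proofs. Let $d\ge3$ and let $\nu$ be the Newtonian equilibrium measure of a smooth compact set $K$ of capacity $R$. The probability that Brownian motion started at $x$ avoids $K$ is
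\[
h(x)=(d-2)R^{d-2}\big(g(R)-U^\nu(x)\big).
\]
This is the Brownian counterpart of the harmonic functions in \cite{DKW}. For $t>0$ the set $\{h\le 1-\ee^{-(d-2)t}\}$ has Newtonian capacity $R\ee^t$, and $\nu_t$ is its hitting distribution from infinity. The chance of going on to a lower level of $h$ is the same from all points of a level set. So $\nu_t$ is also the law of the point at which $h$ is smallest along the path, given that the minimum is $1-\ee^{-(d-2)t}$. As in the Lamperti--Kiu representation, $t$ plays the role of a logarithmic radius, and the position divided by $\ee^t$ plays the role of an angle.

Truncation of potentials is a classical form of balayage. Monotone quantities along the level sets of Green functions and capacitary potentials were found by Colding \cite{Col} and by Agostiniani and Mazzieri \cite{AM}. Theirs are single surface integrals, controlled by Bochner's formula, whereas ours is a double integral. Formally, the truncated potentials in \eqref{flow}, as functions of the truncation level, solve the equation $\ddot\varphi\,\Delta\varphi=|\nabla\dot\varphi|^2$, a version of the geodesic equation of Donaldson \cite{Don}. The property we exploit is that the momentum of the flow $(\nu_t)$ is a gradient. It implies that the second derivative of an energy involves only the Laplacian of the kernel, and not its full Hessian.

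\section{Proofs}

\subsection{Proof of Theorem \ref{thm_energy}}
Call a probability measure \emph{regular} if it has a density $\rho\in C^\infty(\mR^d)$ with $\{\rho>0\}=\{|x|<L\}$ for some $L>0$. We first prove \eqref{main} for regular measures and smooth kernels, by studying the flow \eqref{flow} for one point and then for two. Afterwards we remove these restrictions and treat the case of equality.

\subsubsection{\underline{One point}}
Let $\nu\in\cM_R$ be regular, with $\rho$ and $L$ as above. Then $u=U^\nu$ is smooth. Put
\[
a(t)=g(R\ee^t),\qquad b(t)=-a'(t)=(R\ee^t)^{2-d},
\]
and
\[
D_t=\{u>a(t)\},\qquad \Sigma_t=\{u=a(t)\}.
\]
Since $u(x)\le g(|x|-L)$ for $|x|>L$, both sets lie in $B_{R\ee^t+L}$. The function $u\wedge a(t)=u-(u-a(t))_+$ is superharmonic. Therefore $\nu_t$ is a non-negative measure supported in $B_{R\ee^t+L}$, and for every $f\in C^\infty(\mR^d)$
\begin{equation}\label{mf}
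m_f(t):=\int f\,\dd\nu_t=\int f\,\dd\nu+\frac1\omega\int (u-a(t))_+\,\Delta f\,\dd x .
\end{equation}
In particular $\nu_t$ is a probability measure. The assumption $\nu\in\cM_R$ gives
\begin{equation}\label{start}
\nu_0=\nu .
\end{equation}

By Sard's theorem, $a(t)$ is a regular value of $u$ for almost every $t$. For such $t$ the set $\Sigma_t=\partial D_t$ is a smooth compact hypersurface, possibly empty, with outer unit normal $n=-\nabla u/|\nabla u|$ and surface measure $\dd S$. We define the velocity
\[
v_t=\frac{b(t)}{|\nabla u|}\,n\quad\text{on }\Sigma_t,\qquad v_t=0\quad\text{elsewhere.}
\]

\begin{lemma}\label{lem_one}
Let $f\in C^\infty(\mR^d)$.
\begin{enumerate}[\rm(i)]
\item Whenever $a(t)$ is a regular value,
\begin{equation}\label{grad}
\int f\,v_t\,\dd\nu_t=\frac{b(t)}{\omega}\int_{D_t}\nabla f\,\dd x .
\end{equation}
\item The function $t\mapsto\int|v_t|^2\,\dd\nu_t$ is locally integrable. The function $m_f$ is $C^1$, its derivative is locally absolutely continuous, and for almost every $t$
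\begin{equation}\label{one}
m_f'=\int v_t\cdot\nabla f\,\dd\nu_t,\qquad 
m_f''+(d-2)m_f'=\int|v_t|^2\Delta f\,\dd\nu_t .
\end{equation}
\item For $t\ge0$ the image of $\nu_t$ under $x\mapsto\ee^{-t}x$ is supported in $B_{R+L}$. It converges weakly to $\sigma_R$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Green's formula on $D_t$,
\[
\int_{D_t}(u-a(t))\,\Delta f\,\dd x=-\omega\int_{D_t}f\,\dd\nu+\int_{\Sigma_t}f\,|\nabla u|\,\dd S .
\]
Comparing with \eqref{mf}, we see that $\nu_t$ is the sum of the restriction of $\nu$ to $\mR^d\setminus D_t$ and of the measure $\omega^{-1}|\nabla u|\,\dd S$ on $\Sigma_t$. As $\nu(\Sigma_t)=0$, it follows that
\begin{equation}\label{dens}
v_t\,\dd\nu_t=\frac{b(t)}{\omega}\,n\,\dd S,\qquad |v_t|^2\,\dd\nu_t=\frac{b(t)^2}{\omega}\,\frac{\dd S}{|\nabla u|}.
\end{equation}
The divergence theorem gives \eqref{grad}.

\smallskip

(ii) We first check that the critical set $\{\nabla u=0\}$ is Lebesgue null. The Hessian of $u$ vanishes almost everywhere on this set, while $\Delta u=-\omega\rho<0$ on $\{|x|<L\}$. On the connected set $\{|x|>L\}$ the function $u$ is real analytic and not constant, so its critical points there form a null set as well.

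The coarea formula therefore gives, for every continuous $\varphi$ and all $t_1<t_2$,
\begin{equation}\label{coarea}
\int_{D_{t_2}}\varphi\,\dd x-\int_{D_{t_1}}\varphi\,\dd x=\int_{t_1}^{t_2}b(t)\int_{\Sigma_t}\frac{\varphi}{|\nabla u|}\,\dd S\,\dd t .
\end{equation}
With $\varphi=1$ and \eqref{dens} this proves the local integrability. Next, $(u-a(t))_+=\int_{-\infty}^tb(\tau)\mathbf 1_{D_\tau}\,\dd\tau$, so that \eqref{mf} yields
\[
m_f'(t)=\frac{b(t)}{\omega}\int_{D_t}\Delta f\,\dd x .
\]
The right-hand side is locally absolutely continuous by \eqref{coarea}. The first identity in \eqref{one} follows by applying \eqref{grad} to the partial derivatives of $f$. The second follows by differentiating once more and using $b'=(2-d)b$, \eqref{coarea} and \eqref{dens}.

\smallskip

(iii) The claim about the support is clear. For all $r>0$ we have $g(\ee^tr)-g(\ee^tR)=\ee^{(2-d)t}(g(r)-g(R))$. Applying \eqref{mf} to $f(\ee^{-t}\,\cdot)$ and changing variables, we get
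\[
\int f(\ee^{-t}x)\,\nu_t(\dd x)=\int f(\ee^{-t}x)\,\nu(\dd x)+\frac1\omega\int_{B_{R+L}}\big(u_t-g(R)\big)_+\Delta f\,\dd x,
\]
where $u_t(x)=\int g(|x-\ee^{-t}y|)\,\nu(\dd y)$. By continuity of translations, $u_t\to g(|\cdot|)$ in $L^1_{\rm loc}$. Hence the right-hand side converges to
\[
f(0)+\frac1\omega\int\big(g(|x|)-g(R)\big)_+\Delta f(x)\,\dd x=\int f\,\dd\sigma_R .
\]
The last equality holds because $(g(|\cdot|)-g(R))_+=U^{\delta_0}-U^{\sigma_R}$.
\end{proof}

\subsubsection{\underline{Two points}}
Let $\tilde\nu\in\cM_{\tilde R}$ be regular too, and define $\tilde\nu_t$ and $\tilde v_t$ in the same way, with $\tilde R$ in place of $R$. We write $\langle\,\cdot\,\rangle_t$ for integration with respect to $\nu_t(\dd x)\,\tilde\nu_t(\dd y)$. Inside these brackets
\[
z=x-y,\qquad w=v_t(x)-\tilde v_t(y)
\]
are the relative position and the relative velocity of the two points. The next lemma is the main step.

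\begin{lemma}\label{lem_two}
Let $H=H(t,z)$ be smooth on $\mR\times\mR^d$ and put $\Psi(t)=\langle H\rangle_t$. Then $\Psi$ is $C^1$, its derivative is locally absolutely continuous, and for almost every $t$
\begin{align}
\Psi'&=\big\langle \partial_tH+w\cdot\nabla H\big\rangle_t,\label{first}\\
\Psi''&=\big\langle \partial_t^2H+2\,w\cdot\nabla\partial_tH-(d-2)\,w\cdot\nabla H+|w|^2\Delta H\big\rangle_t .\label{second}
\end{align}
Here $\nabla$ and $\Delta$ act on $z$.
\end{lemma}

\begin{proof}
We begin with $H=\ee^{\ii\xi\cdot z}$ for some $\xi\in\mR^d$. Set
\[
m=\int \ee^{\ii\xi\cdot x}\,\dd\nu_t,\qquad A=\int \ee^{\ii\xi\cdot x}\,v_t\,\dd\nu_t,\qquad Q=\int \ee^{\ii\xi\cdot x}\,|v_t|^2\,\dd\nu_t .
\]
Define $\tilde m,\tilde A,\tilde Q$ in the same way from $\tilde\nu_t$ and $\tilde v_t$, but with $-\xi$ in place of $\xi$. Then $\Psi=m\tilde m$, and \eqref{one} reads
\begin{align*}
m'&=\ii\xi\cdot A,& m''+(d-2)m'&=-|\xi|^2Q,\\
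\tilde m'&=-\ii\xi\cdot\tilde A,& \tilde m''+(d-2)\tilde m'&=-|\xi|^2\tilde Q,
\end{align*}
with the dot product extended bilinearly to $\mathbb C^d$. The product rule gives $\Psi'=\ii\xi\cdot(A\tilde m-m\tilde A)$, which is \eqref{first}.

By \eqref{grad}, both $A$ and $\tilde A$ are complex multiples of $\xi$. Consequently
\[
m'\tilde m'=(\xi\cdot A)(\xi\cdot\tilde A)=|\xi|^2\,A\cdot\tilde A ,
\]
and so
\[
\Psi''+(d-2)\Psi'=-|\xi|^2\big(Q\tilde m-2A\cdot\tilde A+m\tilde Q\big)
=\big\langle|w|^2\Delta H\big\rangle_t .
\]
This is \eqref{second}. By the product rule again, both formulas hold for $H=\chi(t)\ee^{\ii\xi\cdot z}$ with $\chi$ smooth.

For general $H$, restrict $t$ to a compact interval. Then $z$ stays in a bounded set, so we may cut $H$ off in $z$ and write
\[
H(t,z)=\int\chi(t,\xi)\,\ee^{\ii\xi\cdot z}\,\dd\xi .
\]
Here $\chi$, $\partial_t\chi$ and $\partial_t^2\chi$ decay faster than any power of $|\xi|$, uniformly in $t$. The formulas above show that $m\tilde m$ and its first two derivatives are bounded almost everywhere by
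\[
C(1+|\xi|^2)\Big(1+\int|v_t|^2\,\dd\nu_t+\int|\tilde v_t|^2\,\dd\tilde\nu_t\Big),
\]
where $C$ depends only on $d$. The last factor is integrable in $t$ by Lemma \ref{lem_one}. By Fubini's theorem, the first two weak derivatives of $\Psi=\int\chi\, m\tilde m\,\dd\xi$ are therefore integrable and are obtained by differentiating under the integral sign. As $\Psi$ is continuous, the lemma follows.
\end{proof}

For a radial kernel on the logarithmic scale, the terms in Lemma \ref{lem_two} combine to a square.

\begin{lemma}\label{lem_mono}
Let $k\in C^\infty(\mR^d)$ be radial and put $\Psi(t)=\langle k(\ee^{-t}z)\rangle_t$. For almost every $t$,
\begin{equation}\label{key}
\Psi''(t)-(d-2)\Psi'(t)=\ee^{-2t}\,\big\langle |w-z|^2\,(\Delta k)(\ee^{-t}z)\big\rangle_t .
\end{equation}
If $k$ is also superharmonic, then $\Psi$ is non-decreasing and \eqref{main} holds for $\nu$ and $\tilde\nu$.
\end{lemma}

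\begin{proof}
Let $H(t,z)=k(\ee^{-t}z)$ and $\cD=z\cdot\nabla$. Then $\partial_tH=-\cD H$ and $\partial_t^2H=\cD^2H$. Put $G=\cD H+(d-2)H$. Lemma \ref{lem_two} gives
\[
\Psi''-(d-2)\Psi'=\big\langle z\cdot\nabla G-2\,w\cdot\nabla G+|w|^2\Delta H\big\rangle_t .
\]
Since $H$ is radial, we have $G=r\,\partial_rH+(d-2)H$ with $r=|z|$. Hence $\partial_rG=r\,\partial_r^2H+(d-1)\partial_rH=r\Delta H$, that is,
\[
\nabla G=z\,\Delta H .
\]
This proves \eqref{key}.

By \eqref{start} and Lemma \ref{lem_one}(iii),
\begin{equation}\label{ends}
\Psi(0)=\cE_k(\nu,\tilde\nu),\qquad \lim_{t\to\infty}\Psi(t)=\cE_k(\sigma_R,\sigma_{\tilde R})\in\mR .
\end{equation}
If $\Delta k\le0$, then \eqref{key} shows that $\ee^{-(d-2)t}\Psi'(t)$ is non-increasing. Suppose that $\Psi'(t_0)<0$ for some $t_0$. Then
\[
\Psi'(t)\le\ee^{(d-2)(t-t_0)}\Psi'(t_0)\le\Psi'(t_0)\qquad\text{for all }t\ge t_0 .
\]
Thus $\Psi(t)\to-\infty$, which contradicts \eqref{ends}. So $\Psi'\ge0$ everywhere, and \eqref{ends} gives \eqref{main}.
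\end{proof}

\subsubsection{\underline{General measures and kernels}}
Let $\nu\in\cM_R$ be arbitrary. The potential of $\eta_L(x)\,\dd x$ is radial and superharmonic, so it is largest at the origin, where it equals $\int g(L|y|)\eta(y)\,\dd y$. As $L\to\infty$ this decreases to $\inf g<g(R)$. We can therefore fix $L$ such that $\eta_L(x)\,\dd x\in\cM_R$ and $\supp\nu\subset B_{L-1}$.

The class $\cM_R$ is convex and is preserved by convolution with compactly supported probability measures. Hence, for $0<\delta<1$, the density
\[
(1-\delta)\,\nu*\eta_\delta+\delta\,\eta_L
\]
defines a regular element of $\cM_R$. These measures are supported in $B_L$ and converge weakly to $\nu$ as $\delta\downarrow0$. Approximating $\tilde\nu$ in the same way, we obtain \eqref{main} from Lemma \ref{lem_mono} for all $\nu$ and $\tilde\nu$, provided that $k$ is smooth.

For a general radial superharmonic $k$, apply this to $k*\eta_\delta$ and let $\delta\downarrow0$. These kernels increase to $k$ and are bounded below on compact sets, so \eqref{main} follows by monotone convergence.

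\subsubsection{\underline{The case of equality}}
Let $-2<p<d-2$. Both sides of \eqref{main} are finite by \eqref{kpg}, and common translates of $\sigma_R$ and $\sigma_{\tilde R}$ clearly give equality. For the converse we perturb the kernel.

Choose $M>R+\tilde R$ such that $|x-y|<M$ for all $x\in\supp\nu$ and $y\in\supp\tilde\nu$, and put
\[
\varepsilon=\frac{d-2-p}{2d}\,M^{-p-2}>0 .
\]
Let $\kappa(r)=k_p(r)+\varepsilon r^2$ for $r\le M$. Extend $\kappa$ to a $C^1$ function on $(0,\infty)$ by keeping $r^{d-1}\kappa'(r)$ constant for $r\ge M$. On $(0,M]$ we have
\[
r^{d-1}\kappa'(r)=-r^{d-2-p}+2\varepsilon r^d .
\]
This tends to $0$ as $r\downarrow0$, and it is non-increasing by the choice of $\varepsilon$. So $\kappa$ satisfies \eqref{crit}, and \eqref{main} applies to $\kappa(|\cdot|)$.

Let $c,\tilde c$ be the barycentres of $\nu,\tilde\nu$, and let $\theta,\tilde\theta\geq 0$ be given by $\theta^2=\int|x-c|^2\,\nu(\dd x)$ and $\tilde\theta^2=\int|y-\tilde c|^2\,\tilde\nu(\dd y)$. Inequality \eqref{main} for $\kappa(|\cdot|)$ becomes
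\begin{equation}\label{deficit}
\cE_p(\sigma_R,\sigma_{\tilde R})-\cE_p(\nu,\tilde\nu)\ \ge\ \varepsilon\Big((\theta^2-R^2)+(\tilde\theta^2-\tilde R^2)+|c-\tilde c|^2\Big).
\end{equation}
The function $r\mapsto g(\sqrt r)$ is strictly convex. By Jensen's inequality,
\[
g(\theta)\le U^\nu(c)\le g(R).
\]
Thus $\theta\ge R$, and $\theta=R$ forces $\nu$ to be carried by the sphere $c+\partial B_R$. In that case $\cE_{d-2}(\nu)\le g(R)$ shows that $\nu$ is the Newtonian equilibrium measure of this sphere, which is uniform. The same applies to $\tilde\nu$. If the left-hand side of \eqref{deficit} vanishes, then $\theta=R$, $\tilde\theta=\tilde R$ and $c=\tilde c$. This completes the proof of Theorem \ref{thm_energy}. \qed

\subsection{Proof of Theorem \ref{thm_cap}}
The second inequality in \eqref{chain} is fact (iii) of Section \ref{sec:pre}. For the first we may assume that $R=\Capa_{d-2}(K)>0$. The Newtonian equilibrium measure $\mu$ of $K$ lies in $\cM_R$, and we use it as a competitor in \eqref{defcap}. By Theorem \ref{thm_energy} and \eqref{ball},
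\begin{equation}\label{test}
k_p\big(\Capa_p(K)\big)\le\cE_p(\mu)\le\cE_p(\sigma_R)=k_p(c_pR).
\end{equation}
Since $k_p$ is strictly decreasing, $\Capa_p(K)\ge c_pR$.

\smallskip

Suppose that $\Capa_p(K)=c_pR>0$. Then both inequalities in \eqref{test} are equalities. By Theorem \ref{thm_energy}, $\mu$ is uniform on the boundary of a closed ball $B$ of radius $R$, so $\partial B\subset K$. Moreover, $\mu$ minimises $\cE_p$ on $K$.

The function $x\mapsto\int k_p(|x-y|)\,\mu(\dd y)$ equals $\cE_p(\mu)$ on $\partial B$, by symmetry. It is strictly smaller outside $B$, because moving $x$ radially outwards from $\partial B$ increases $|x-y|$ for every $y\in\partial B$. If $K\setminus B$ carried a probability measure $\lambda$ with $\cE_p(\lambda)<\infty$, we would therefore have $\cE_p(\mu,\lambda)<\cE_p(\mu)$. For small $\delta>0$ this would give
\[
\cE_p\big((1-\delta)\mu+\delta\lambda\big)=\cE_p(\mu)+2\delta\big(\cE_p(\mu,\lambda)-\cE_p(\mu)\big)+O(\delta^2)<\cE_p(\mu),
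\]
which is impossible. Hence $K\setminus B$ is $p$-polar.

Conversely, assume that $\partial B\subset K$ and that $K\setminus B$ is $p$-polar. Every probability measure on $K$ of finite $p$-energy is then carried by $B$. By \eqref{kpg} the same is true of measures of finite Newtonian energy. Both equilibrium measures of $B$ live on $\partial B$, so $K$ and $B$ have the same $p$-capacity and the same Newtonian capacity. Thus the first inequality in \eqref{chain} is an equality.

\smallskip

Finally, suppose that $|K|>0$ and that all three terms in \eqref{chain} agree. The ball $B$ found above then has volume $|K|$, and $K\setminus B$ is $p$-polar, hence Lebesgue null. So the closed set $K\cap B$ has full measure in $B$, which means that $B\subset K$. The converse follows from the previous paragraph. \qed

\begin{remark}
By \eqref{chain}, every lower bound for Newtonian capacity transfers to $\Capa_p/c_p$ with no loss. For $d\ge3$, De Philippis et al.\ \cite{DMM} improved the isocapacitary inequality by a factor $1+C\mathcal A(K)^2$. Here $\mathcal A(K)$ is the infimum of $|K\triangle B|/|B|$ over balls $B$ of volume $|K|>0$, and $C>0$ depends only on $d$. The same factor can therefore be inserted in \eqref{iso}, simultaneously for all $-2<p<d-2$.
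\end{remark}

\subsection{Proof of Theorem \ref{thm_sym}}
We test $f$ against equilibrium measures inside its level sets, and then construct $F$ by duality. Write $f=I_s\phi$. Since $|f|\le I_s|\phi|$, we may assume that $\phi\ge0$. Then $f$ is defined everywhere, with values in $[0,\infty]$. By the Sobolev embedding $f\in L^{2d/p}$, so $f^*$ is finite on $(0,\infty)$. It is also non-increasing and right-continuous.

Let $(\cdot,\cdot)$ denote the inner product of $L^2(\mR^d)$. The composition formula $I_sI_s=I_{2s}$ (Chapter I of \cite{Lan}) gives
\begin{equation}\label{comp}
(I_s\nu,I_s\tilde\nu)=\gamma_{2s}\iint|x-y|^{-p}\,\nu(\dd x)\,\tilde\nu(\dd y)
\end{equation}
for probability measures $\nu$ and $\tilde\nu$. As $0<p<d-2$, the kernel $|x|^{-p}$ is superharmonic. Put $e_r=I_s\sigma_r$. These functions are positive and radial, and by \eqref{ball} and \eqref{comp}
\begin{equation}\label{norm}
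\|e_r\|_2^2=\gamma_{2s}(c_pr)^{-p}.
\end{equation}
If $\psi\in L^2(\mR^d)$ is non-negative and radial, then $I_s\psi$ is radial, and Tonelli's theorem gives
\begin{equation}\label{eval}
I_s\psi(x)=(\psi,e_{|x|}),\qquad x\ne0 .
\end{equation}
In particular $r\mapsto(e_{r'},e_r)$ is non-increasing for each $r'$, because it is the profile of the radial superharmonic function $I_{2s}\sigma_{r'}$.

\begin{lemma}\label{lem_dual}
For all $r_1,\dots,r_N>0$ and $\beta_1,\dots,\beta_N\ge0$,
\[
\sum_{i=1}^N\beta_if^*(r_i)\le\|\phi\|_2\,\Big\|\sum_{i=1}^N\beta_ie_{r_i}\Big\|_2 .
\]
\end{lemma}

\begin{proof}
Fix real numbers $\lambda_i<f^*(r_i)$. The set $\{f>\lambda_i\}$ has measure larger than $|B_{r_i}|$, so it contains a compact set $K_i$ with $|K_i|\ge|B_{r_i}|$. By facts (i) and (iii) of Section \ref{sec:pre}, the Newtonian equilibrium measure $\mu_i$ of $K_i$ belongs to $\cM_{r_i}$. Theorem \ref{thm_energy} and \eqref{comp} show that $(I_s\mu_i,I_s\mu_j)\le(e_{r_i},e_{r_j})$ for all $i$ and $j$. Hence
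\[
\sum_i\beta_i\lambda_i\le\sum_i\beta_i\int f\,\dd\mu_i=\Big(\phi,\sum_i\beta_iI_s\mu_i\Big)\le\|\phi\|_2\,\Big\|\sum_i\beta_ie_{r_i}\Big\|_2 .
\]
Now let $\lambda_i\uparrow f^*(r_i)$.
\end{proof}

Enumerate the positive rationals as $r_1,r_2,\dots$. For each $N$ consider
\[
2\sum_{i=1}^N\beta_if^*(r_i)-\Big\|\sum_{i=1}^N\beta_ie_{r_i}\Big\|_2^2,\qquad \beta\in[0,\infty)^N .
\]
All the products $(e_{r_i},e_{r_j})$ are positive, so this function attains its maximum. Let $\beta$ be a maximiser and put $\psi_N=\sum_i\beta_ie_{r_i}$. Increasing a single coefficient cannot increase the value, and neither can multiplying all coefficients by a common factor. This gives
\[
(\psi_N,e_{r_i})\ge f^*(r_i)\quad\text{for }i\le N,\qquad \|\psi_N\|_2^2=\sum_{i=1}^N\beta_if^*(r_i).
\]
By Lemma \ref{lem_dual}, the second relation implies $\|\psi_N\|_2\le\|\phi\|_2$.

Let $\psi$ be a weak subsequential limit of $(\psi_N)$ in $L^2(\mR^d)$, and put $F=I_s\psi$. Then $\psi$ is non-negative and radial, and $\|F\|_{\dot H^s}\le\|f\|_{\dot H^s}$. By \eqref{eval} the profile of $F$ is $r\mapsto(\psi,e_r)$. It is a pointwise limit of non-increasing functions, and it dominates $f^*$ at every positive rational. For arbitrary $r>0$ and rational $r'>r$ we thus have
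\[
(\psi,e_r)\ge(\psi,e_{r'})\ge f^*(r').
\]
Letting $r'\downarrow r$ proves that $F(x)\ge f^*(|x|)$ for all $x\ne0$.

In particular $f^*(r)\le\|f\|_{\dot H^s}\|e_r\|_2$, which is \eqref{weak} by \eqref{norm}. For the optimality take $f=I_se_1=I_{2s}\sigma_1$. This function is continuous, radial and radially non-increasing, and it vanishes at infinity. Hence $f^*(1)=(e_1,e_1)=\|f\|_{\dot H^s}\|e_1\|_2$, and equality holds in \eqref{weak}. \qed

\end{document}
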